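\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\p}{\partial}
\newcommand{\les}{\lesssim}
\newcommand{\z}{\bar z}
\newcommand{\LL}{\bar L}
\newcommand{\ep}{\epsilon}
\newcommand{\XX}{\mathcal X}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Imm}{Im}
\DeclareMathOperator{\Rre}{Re}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}
\title[Spectral Multipliers on Polynomial Models]
{Spectral Multipliers for $\Box_b$ on Polynomial Models in $\C^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the smoothness needed in a Mikhlin--H\"ormander theorem for the Kohn
Laplacian on $\{\Imm z_2=p(z_1)\}$, where $p$ is a subharmonic, nonharmonic
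polynomial. Let $b$ be the number of components of $\{\triangle p>0\}$ on which
$\triangle p$ is bounded. We prove that every order above $2+b/2$ suffices,
whatever the type, and that for each $b\ge10$ there is a model on which no order
below $b/2-1$ suffices. Thus half the topological dimension is not always enough.
We show that it is enough on all homogeneous, tube and sum of squares models.
\end{abstract}
\maketitle

\section{Introduction.}

Our aim is to decide how smooth $F$ must be for $F(\Box_b)$ to be bounded on $L^q$
when $\Box_b$ is the Kohn Laplacian of a polynomial model. Fix a subharmonic,
nonharmonic polynomial $p$ and identify $M^p=\{\Imm z_2=p(z_1)\}$ with $\C\times\R$.
Set
\[
\LL=\p_{\z}-ip_{\z}\p_t,\qquad L=\p_z+ip_z\p_t,\qquad \Box=\Box_b=\LL^*\LL=-L\LL .
\]
A Fourier transform in $t$ replaces $\LL$ by $\bar Z_{\tau p}=\p_{\z}+\tau p_{\z}$,
which Christ \cite{Ch91} studied for $\tau=1$. Raich \cite{Rai} identified the
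one-parameter families that correspond to nonisotropic smoothing operators, and
he proved $L^q$ bounds, uniform in $\tau$, for those of order $0$. His conditions
control all derivatives in $\tau$. For $F(\Box_b)$ with $F$ of limited smoothness
they are not available, and the problem is to find what a $\tau$-derivative costs.

Fix a nonzero $\phi\in C_c^\infty(0,\infty)$ and put
\[
\|F\|_{(s)}=|F(0)|+\sup_{r>0}\|\phi\,F(r\,\cdot)\|_{C^s}.
\]
The \emph{threshold} $\varsigma(p)$ is the infimum of those $s$ for which
$\|F\|_{(s)}<\infty$ implies that $F(\Box_b)$ is bounded on $L^q(M^p)$ for all
$1<q<\infty$.

\subsection{Earlier multiplier theorems.}
For sub-Laplacians on stratified groups, any order above half the homogeneous
dimension $Q$ suffices \cite{ChM,MaMe}. M\"uller and Stein \cite{MS} and Hebisch
\cite{He} discovered that on Heisenberg groups half the topological dimension is
enough. That number is a lower bound for every sub-Laplacian \cite{MM,MMN}. It has
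been shown to be the threshold for $\Box_b$ on spheres \cite{CCMS,Ma}, for
Grushin operators of arbitrary step in the plane \cite{DM}, and for the Engel
group \cite{HY}, among other cases.

On weakly pseudoconvex hypersurfaces, the closest work is that of Street \cite{St}.
Building on the heat kernel estimates of Nagel and Stein \cite{NS}, he proved a
multiplier theorem of ($L^2$ Sobolev) order greater than $(Q+1)/2$. On $M^p$ we
have $Q=\deg p+2$, so this bound grows with the type. It is natural to ask
whether the truth is $3/2$ for every $p$.

\subsection{The role of closed curves.}
The fiber of $\Box_b$ at $\tau$ is a magnetic Schr\"odinger operator with field
$\tau\triangle p$. At large $|\tau|$, its low energy states live near the curve
$\{\triangle p=0\}$. A wave that circles a loop of this curve is displaced in $t$ by
the flux through the loop. If it can branch among $b$ loops with incommensurable
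fluxes, it spreads as though the $t$-axis had $b$ dimensions. We show that this
happens, and that apart from a bounded number of derivatives it is the only
source of loss.

The branching is that of the network model of Chalker and Coddington \cite{CC}.
Rigorous analyses of such branching go back to Helffer and Sj\"ostrand \cite{HS}.
The use of curvature in Section \ref{sec:lower} is the classical one from the
Bochner--Riesz problem. The commutator in Section \ref{sec:sharp} is a virial
identity, and we integrate it by a device from Peller's work on operator
Lipschitz functions \cite{Pe}.

\section{Main Results.}

Let $b(p)$ be the number of connected components of $\{\triangle p>0\}$ on which
$\triangle p$ is bounded.

\begin{Theorem}\label{thm:upper}
For every subharmonic, nonharmonic polynomial, $\varsigma(p)\le2+b(p)/2$. If
$\|F\|_{(s)}<\infty$ for some $s>2+b(p)/2$, then $F(\Box_b)$ is also of weak type $(1,1)$.
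\end{Theorem}

For example, if $\triangle p$ is nonconstant with finitely many zeros, then
$\varsigma(p)\le2$ regardless of the degree. The term $b(p)/2$ is really needed.

\begin{Theorem}\label{thm:lower}
For every integer $b\ge10$ there is a subharmonic, nonharmonic polynomial with
$b(p)=b$ and $\varsigma(p)\ge b/2-1$.
\end{Theorem}

Hence no multiplier theorem of a fixed finite order holds on all polynomial
models in $\C^2$, although each has dimension three. The order $3/2$ does hold on
the most familiar ones.

\begin{Theorem}\label{thm:sharp}
Suppose there is a Lipschitz vector field $V$ on $\C$ with
$\dv((\triangle p)V)=\triangle p$. If $\|F\|_{(s)}<\infty$ for some $s>3/2$, then
$F(\Box_b)$ is of weak type $(1,1)$ and bounded on $L^q$, $1<q<\infty$.
Such a $V$ exists in each of these cases:
\begin{enumerate}
\item $p$ is homogeneous;
\item $p$ depends only on $\Rre z$;
\item $\triangle p$ has finitely many zeros $z_j$, is comparable to a power of
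$|z-z_j|$ near each, and is comparable to $|z|^{\deg p-2}$ near infinity. This
includes $p=\sum|h_j|^2$ with $h_j$ holomorphic polynomials.
\end{enumerate}
\end{Theorem}

The number $3/2$ cannot be lowered. Dilating about a point where $\triangle p>0$
transplants a multiplier theorem to the Heisenberg group, where this lower bound
is known; see \cite{Ma}. We do not determine the exact threshold in
Theorem \ref{thm:lower}, nor whether $b(p)=0$ always gives $3/2$.

\section{Notation and Definitions.}

\subsection{Geometry and known estimates.}
Write $z=x_1+ix_2$, $B=\triangle p$, $D=\deg p$ and $A=p_{x_2}dx_1-p_{x_1}dx_2$, so that
$dA=-B\,dx_1\wedge dx_2$. Let $2\LL=X_1+iX_2$ with $X_j$ real. A curve is
\emph{horizontal} if $dt=A$ along it. Its length is that of its projection to
$\C$, and $d$ is the resulting distance. As in \cite{Rai},
\[
\Lambda(z,\delta)=\sum_{j,k\ge1}\frac{|\p_z^j\p_{\z}^kp(z)|}{j!\,k!}\,\delta^{j+k}.
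\]
Constants in $\les$ may depend on $p$. Let $\tilde\Box=-\LL L$. It is the complex
conjugate of $\Box$, and $\LL\Box=\tilde\Box\LL$. We use the following facts.
\begin{enumerate}
\item[(K1)] A ball of radius $r$ about $(z,t)$ has measure $\sim r^2\Lambda(z,r)$.
On it, $\Lambda(z,r)\p_t$ is a bounded combination of commutators of the
$rX_j$ \cite{NSW}.
\item[(K2)] The kernel of $\Psi_r=r^2\Box e^{-r^2\Box}$ satisfies, for all $I,J,N$
\cite{NS},
\[
|X^I_\xi X^J_{\xi'}\Psi_r(\xi,\xi')|\les
r^{-|I|-|J|}\,|\mathrm{Ball}(\xi',r)|^{-1}\big(1+d(\xi,\xi')/r\big)^{-N}.
\]
\item[(K3)] $\cos(s\sqrt\Box)$ propagates supports with speed at most $1$ \cite{St}.
\item[(K4)] The Szeg\"o projection is a Calder\'on--Zygmund operator for $d$
\cite{NRSW}.
\end{enumerate}

\subsection{Normalized models.}
Given a ball of radius $r$ centered over $w\in\C$, translate, remove the harmonic
terms of $p$ at $w$ by a shear in $t$, and dilate $z$ by $r$ and $t$ by
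$\Lambda(w,r)$. The ball becomes the unit ball at the origin, and $r^2\Box$ becomes
the Kohn Laplacian of a polynomial with bounded coefficients and $\Lambda(0,1)=1$.
We call this a \emph{normalized model}. All estimates below are uniform over the
normalized models of $p$.

In a normalized model, a \emph{bump} is a smooth function supported in a fixed
bounded set, with fixed bounds on its derivatives. Put $\Psi=\Psi_1$ and
$\Theta=\Box\Psi$. For $R\ge2$, a function $G$ on $\R$ is \emph{$R$-admissible} if it
is even, $\supp\hat G\subset[-R,R]$ and $\|G\|_\infty+\|G\|_1\le1$. For
$\sigma\in\R\setminus\{0\}$ write $\psi_\sigma=\chi(D_t/\sigma)\psi$, where
$\chi\in C_c^\infty(\frac12,2)$ generates a dyadic partition of unity. For a bump,
\begin{equation}\label{eq:bump}
\|X^I\psi_\sigma\|_2+\|t\p_t\psi_\sigma\|_2\les|\sigma|^{1/2}(1+|\sigma|)^{-N}.
\end{equation}
In Sections \ref{sec:red}--\ref{sec:sharp}, \emph{negligible} means $O(R^{-N})$ for
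every $N$.

\section{Reduction to One Frequency.}\label{sec:red}

\begin{Proposition}\label{prop:red}
Let $\alpha\ge1$. Suppose that for each $\ep>0$, all bumps $\psi$ and all
$R$-admissible $G$,
\begin{equation}\label{eq:goal}
\|\Theta G(\sqrt\Box)\psi_\sigma\|_1\le C_\ep R^{\alpha+C\ep},\qquad
R^{-D}\le|\sigma|\le R^\ep .
\end{equation}
If $\|F\|_{(s)}<\infty$ for some $s>\alpha$, then $F(\Box)$ is of weak type $(1,1)$ and
bounded on $L^q$, $1<q<\infty$.
\end{Proposition}

\begin{proof}
By (K3), $u=G(\sqrt\Box)\psi$ is supported where $|z|\les R$ and $|t|\les R^D$. Hence
$\|\p_t^Nu\|_1\les R^D$ for every $N$, and the frequencies $|\tau|\ge R^\ep$ contribute
negligibly to $\|u\|_1$. The transform $\hat u(\cdot,\tau)$ is bounded in $L^2(\C)$,
so by Bernstein's inequality $\p_\tau\hat u$ is $O(R^D)$ there. The part $u_0$ of
$u$ with frequencies $|\tau|\les R^{-D}$ therefore satisfies
$\|(1+R^{-D}|t|)u_0\|_2\les R^{-D/2}$, which gives $\|u_0\|_1\les R$. There remain
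$O(\log R)$ dyadic values of $\sigma$, so
$\|\Theta u\|_1\les R^{\alpha+C\ep}$. By (K2), the mass of $\Theta u$ at distance
more than $R^2$ from the origin is negligible, even with a polynomial weight. Thus
\begin{equation}\label{eq:wt}
\int|\Theta G(\sqrt\Box)\psi|\,(1+d(\cdot,0))^\ep\les R^{\alpha+C\ep}.
\end{equation}

By (K4) we may assume $F(0)=0$. Split $F$ dyadically into pieces $F_r$ supported
where $r^2\lambda\sim1$. After rescaling to $r=1$, a Littlewood--Paley decomposition gives
\[
F_r(\lambda)=\lambda^3e^{-2\lambda}\sum_{R\ \mathrm{dyadic}}c_RG_R(\sqrt\lambda),
\qquad |c_R|\les R^{-s},
\]
with $G_R$ admissible. So $F_r(\Box)=\sum c_R\Theta G_R(\sqrt\Box)\Psi$. By (K2) and a
partition of unity, $\Psi(\cdot,\xi')$ and $X_{\xi'}\Psi(\cdot,\xi')$ are sums of bumps on
unit balls with rapidly decreasing coefficients. For small $\ep$, \eqref{eq:wt}
shows that the kernel $k_r$ of $F_r(\Box)$ satisfies
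\[
\int|k_r(\xi,\xi')|\big(1+d(\xi,\xi')/r\big)^\ep d\xi\les1,\qquad
\int|X_{\xi'}k_r(\xi,\xi')|\,d\xi\les r^{-1}.
\]
These imply H\"ormander's condition for $\sum k_r$. Calder\'on--Zygmund theory and
duality finish the proof.
\end{proof}

\section{The Topological Bound.}

We prove Theorem \ref{thm:upper} with three lemmas. Write $b=b(p)$.

\begin{Lemma}\label{lem:holes}
There is $C$ such that for every $c>0$ one can find $c'\in[c,Cc]$ for which
$\{B>c'\}$ has at most $b$ bounded components.
\end{Lemma}

\begin{proof}
The critical set of $B$ has finitely many components, and $B$ is constant on each.
A bounded component of $\{B>c\}$ contains one of them. So there are none when
$c\ge c_1$, where $c_1$ exceeds all critical values.

Join by a path in $\{B>0\}$ any two critical components that lie in the same
component of $\{B>0\}$. If $B$ is unbounded on that component, join them also to a
point where $B>c_1$. Let $c_0>0$ be less than the minimum of $B$ on these finitely
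many paths. For $c\le c_0$, each component of $\{B>0\}$ contains at most one
bounded component of $\{B>c\}$, and none if $B$ is unbounded on it. Take $c'=c$
if $c\le c_0$, and $c'=\max(c,c_1)$ otherwise.
\end{proof}

The constant $C$ is unchanged by normalization. Fix $\sigma$ as in \eqref{eq:goal}
and put $\ep_1=(D+2)\ep$. Let
\[
\Omega=\{z:|\sigma|\Lambda(z,1)\le R^{\ep_1}\},\qquad
\mathcal B=\{|z|\le R^\ep,\ |t|\le R(1+|\sigma|^{-1})\},
\]
and let $\Omega_r$ be the $r$-neighborhood of $\Omega$. We may assume $R$ is large, so
that $\mathcal B$ lies over $\Omega$. Let $\mathcal E$ be the set of endpoints of
horizontal curves of length at most $2R$ that start in $\mathcal B$ and stay over
$\Omega_{1/2}$.

\begin{Lemma}\label{lem:vol}
$|\mathcal E|\les R^{4+b+\ep_1}/|\sigma|$.
\end{Lemma}

\begin{proof}
On $\Omega_1$ we have $B\le c:=CR^{\ep_1}/|\sigma|$. Choose $c'$ by Lemma
\ref{lem:holes}, and let $\Phi_j$ be the integrals of $B$ over the bounded
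components of $\{B>c'\}$. Take two of the curves that end over the same $z$. Joining their
starting points by a segment gives a closed curve $\gamma\subset\Omega_{1/2}$ of
length $O(R)$. The two values of $t$ differ by
$\int_\gamma A+O(R^{2+\ep_1}/|\sigma|)$.

The winding number $n_\gamma$ is constant on each component of $\{B>c'\}$ and vanishes on
the unbounded ones. On the bounded ones it is $O(R)$, since they are at
distance at least $1/2$ from $\gamma$. The isoperimetric inequality gives
$\int|n_\gamma|\les R^2$. Therefore
\[
\int_\gamma A=-\int n_\gamma B=\sum_jn_j\Phi_j+O(R^{2+\ep_1}/|\sigma|),\qquad
n_j\in\mathbb Z,\ |n_j|\les R.
\]
Each vertical slice of $\mathcal E$ is thus covered by $O(R^b)$ intervals of length
$O(R^{2+\ep_1}/|\sigma|)$. The projection of $\mathcal E$ has area $O(R^2)$.
\end{proof}

\begin{Lemma}\label{lem:supp}
The $L^1$ norm of $\Theta G(\sqrt\Box)\psi_\sigma$ outside $\mathcal E$ is negligible.
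\end{Lemma}

\begin{proof}
Let $u(s)=\Theta\cos(s\sqrt\Box)\psi_\sigma$ and $\mathbf u=(\p_su,\LL u)$. Then
$\p_s\mathbf u=(L\mathbf u_2,\LL\mathbf u_1)$. By (K1) and (K2), the operators
$\Lambda(z,1)^N\p_t^N\Theta$ and $\Lambda(z,1)^N\p_t^N\LL\Theta$ are bounded on $L^2$.
So $u$ and $\mathbf u$ are negligible in $L^2$ over the complement of $\Omega$.

Take $\zeta(z)$ with bounded gradient, equal to $1$ on $\Omega$ and supported in
$\Omega_{1/2}$. Then $\zeta\mathbf u$ solves the same symmetric system up to a
negligible error. Let $\delta$ be the distance from $\mathcal B$ along horizontal
curves over $\Omega_{1/2}$. Let $\theta$ be smooth and nondecreasing, equal to $0$ on
$(-\infty,0]$ and to $1$ on $[1,\infty)$. Since $|(X_1\delta,X_2\delta)|\le1$,
integration by parts bounds the $s$-derivative of
$\int\theta(\delta-s)|\zeta\mathbf u|^2$ above by a negligible quantity. At $s=0$ the
integral is negligible because $\Theta\psi$ decays rapidly.

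Hence $\p_su$, and then $u$, is negligible in $L^2$ outside $\mathcal E$ for
$0\le s\le R$. So is $\Theta G(\sqrt\Box)\psi_\sigma=\pi^{-1}\int_0^R\hat G(s)u(s)\,ds$.
By (K2) and (K3) this function has negligible $L^1$ norm outside a box of
volume $R^C$, and we apply the Cauchy--Schwarz inequality inside that box.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:upper}]
By \eqref{eq:bump}, $\|\Theta G(\sqrt\Box)\psi_\sigma\|_2\les|\sigma|^{1/2}$. Lemmas
\ref{lem:vol} and \ref{lem:supp} and the Cauchy--Schwarz inequality give
\eqref{eq:goal} with $\alpha=2+b/2$.
\end{proof}

\section{The Sharp Bound.}\label{sec:sharp}

We first produce $V$ in the three cases of Theorem \ref{thm:sharp}. In (1) take
$V=(x_1\p_{x_1}+x_2\p_{x_2})/D$, and in (2) take $V=x_2\p_{x_2}$. In (3), let $z_0=0$ and
\[
BV_j(z)=(z-z_j)\int_0^1rB(z_j+r(z-z_j))\,dr .
\]
Then $\dv(BV_j)=B$. The field $V_0$ is Lipschitz near infinity, and $V_j$ is
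Lipschitz near the zero $z_j$. Write $B(V_j-V_0)=\nabla^\perp\phi_j$ and set
$BV=BV_0+\sum\nabla^\perp(\zeta_j\phi_j)$, where $\zeta_j$ is a cutoff at $z_j$.

The Lipschitz constant $K$ of $V$ is unchanged by normalization. We may take $K\ge1$.

\begin{Lemma}\label{lem:center}
On each disc $|z|\le R$, $R\ge1$, there is a field $V$ with $\dv(BV)=B$,
$|\nabla V|\les1$ and $|V|\les R$.
\end{Lemma}

\begin{proof}
If $|V(0)|\le100KR$, the given field works. Otherwise $|V-V(0)|\le|V(0)|/25$ on
$|z|\le4R$. Let $\kappa(z)$ be the time that the flow of $V$ takes to reach $z$ from
the line through $0$ perpendicular to $V(0)$. On the disc, $V\kappa=1$,
$|\kappa|\le2R/|V(0)|$ and $|\nabla\kappa|\les1/|V(0)|$. The field $(1-e^{-\kappa})V$ has the
required properties.
\end{proof}

\begin{Lemma}\label{lem:virial}
If $\sigma<0$, then $\|G(\sqrt\Box)\psi_\sigma\|_1\les R^{3/2}\log R$.
\end{Lemma}

\begin{proof}
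Put $S=\sqrt\Box$. All functions below are supported over a disc $|z|\le CR$, on
which we take $V=v\p_z+\bar v\p_{\z}$ from Lemma \ref{lem:center}. They also have
only negative frequencies. Since $[\LL,L]=\frac i2B\p_t$, such functions satisfy
\begin{equation}\label{eq:good}
\|Lu\|_2\le\|\LL u\|_2=\|Su\|_2 .
\end{equation}

The equation $\dv(BV)=B$ is the condition for the existence of a real $T$ with
$T_{\z}=ip_{\z}-\frac i2Bv$. We take $T(0)=0$. Let
\[
\XX=(t+T)\p_t+vL+\bar v\LL .
\]
By the choice of $T$, $[\LL,\XX]=v_{\z}L+\bar v_{\z}\LL$. Combining this with its
conjugate, we get, in the sense of distributions,
\begin{equation}\label{eq:comm}
[\Box,\XX]u=-L(v_{\z}Lu)-\LL(\bar v_z\LL u)+(\dv V)\Box u .
\end{equation}

Apply this to the smooth function $u(s)=\cos(sS)\psi_\sigma$. By \eqref{eq:good} and
duality, the first two terms on the right have the form $Sg_1(s)$. The last is
$\p_sg_2(s)$ with $g_2=-(\dv V)\p_su$. Both satisfy $\|g_j\|_2\les\|S\psi_\sigma\|_2$.
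Duhamel's formula and one integration by parts give
\[
\XX u(s)=\cos(sS)\XX\psi_\sigma+\int_0^s\big[\sin((s-s')S)g_1(s')+\cos((s-s')S)g_2(s')\big]ds'.
\]
Multiply by $\hat G(s)/\pi$ and integrate over $[0,R]$, doing the $s$-integral first.
The functions of $S$ that act on $g_j(s')$ are bounded by
\[
\sup_x\Big|\int_{s'}^R\hat G(s)e^{isx}ds\Big|
\les\sup_x\int|G(x')|\min(R,|x-x'|^{-1})\,dx'\les\log R .
\]
On the support of $\psi$ we have $|T|+|v|\les R$, so \eqref{eq:bump} gives
$\|\XX\psi_\sigma\|_2\les R|\sigma|^{1/2}$. Hence $U=G(S)\psi_\sigma$ satisfies
$\|\XX U\|_2\les|\sigma|^{1/2}R\log R$.

By \eqref{eq:good} and $|v|\les R$, the same bound holds for $(t+T)\p_tU$. Since
$(t+T)U$ has frequencies comparable to $\sigma$, we obtain
\[
\big\|\big(1+R^{-1}|\sigma|\,|t+T|\big)U\big\|_2\les|\sigma|^{1/2}\log R .
\]
The inverse square of this weight has integral $O(R^3/|\sigma|)$ over $|z|\le CR$.
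The Cauchy--Schwarz inequality finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
Since $\Theta$ is bounded on $L^1$, Lemma \ref{lem:virial} gives \eqref{eq:goal} with
$\alpha=3/2$ for $\sigma<0$. For $\sigma>0$, write
\[
\Theta G(\sqrt\Box)\psi_\sigma=\LL^*\tilde\Box e^{-\tilde\Box}\,G(\sqrt{\tilde\Box})(\LL\psi)_\sigma .
\]
The operator $\LL^*\tilde\Box e^{-\tilde\Box}$ is bounded on $L^1$ by (K2), and $\LL\psi$ is a
bump. Complex conjugation exchanges $\tilde\Box$ with $\Box$ and reverses the sign of
the frequency, so Lemma \ref{lem:virial} applies again.
\end{proof}

\section{Quasimodes on a Lemniscate.}\label{sec:net}

\subsection{The polynomial and the model operator.}
Fix $b\ge10$ and a large even integer $k\ge200b^2$. Constants may depend on $b$
and $k$, but exponents written as numbers do not. Let
\[
f=1-z^b,\qquad g=|f|^2-1 .
\]
The lemniscate $\{g=0\}$ bounds $b$ petals that meet at $0$. Choose $p$ with
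\begin{equation}\label{eq:p}
\triangle p=|f'|^2g^k\big(2(k+1)+g^{3k}\Pi\big),
\end{equation}
where $\Pi\ge0$ is a polynomial. Then $b(p)=b$. Let $\Phi_j$ be the integral of
$\triangle p$ over the $j$th petal. We choose $\Pi$ so that
\begin{equation}\label{eq:dioph}
|n\cdot\Phi|\ge c|n|^{-b},\qquad n\in\mathbb Z^b\setminus\{0\}.
\end{equation}
To do so, take $\Pi=\sum_{i=1}^bc_i\Pi_i^2$, with real polynomials $\Pi_i$ that
approximate continuous functions supported in the separate petals. Then
$(c_i)\mapsto\Phi$ is an invertible affine map, and \eqref{eq:dioph} holds for almost
all positive $c_i$.

Each of the $b$ sectors $|\arg z-2\pi j/b|<\pi/b$ is mapped conformally by $f$ onto
$\C\setminus[1,\infty)$. We call these sectors \emph{sheets}. On each, use the holomorphic
coordinate $x+iy$ defined by $f=-e^{y-ix}$, $|x|<\pi$. Crossing $x=\pi$ with $y<0$
returns to the same sheet, while crossing with $y>0$ leads to the next one. The area
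element is $W_0\,w\,dx\,dy$, where $W_0$ is a constant and
\[
w=e^{2y}\,|(1-f)/2|^{-2+2/b},\qquad w(x,0)=\cos(x/2)^{-2+2/b}.
\]
With $\rho=|x-\pi|+|y|$, we have $w\sim\rho^{-2+2/b}$ and
$|\p^\alpha w|\les\rho^{-|\alpha|}w$ for $0\le x\le2\pi$, $|y|\le1$.

Let $H_\tau$, $\tau>0$, be the fiber of $4\Box$ at frequency $-\tau$. In any
holomorphic coordinate its quadratic form is
\begin{equation}\label{eq:form}
\int|(\p_x-i\tau A_x)u+i(\p_y-i\tau A_y)u|^2dx\,dy .
\end{equation}
By \eqref{eq:p}, on $\{|y|<1\}$ we have
\begin{equation}\label{eq:A}
A=g^{k+1}dx+A'+\omega,\qquad A'=\Big(\int_0^ye^{2y}g^{4k}\Pi\,dy\Big)dx,\qquad d\omega=0 .
\end{equation}
The periods of $\omega$ around the petals are $-\Phi_j$.

For small $h$, put $\tau_0=2^{-k-1}h^{-k-2}$, $y=hY$ and
$\mathcal N=\{|Y|<h^{-4/k}\}$. Let $\mathcal H$ be the Dirichlet operator on
$\mathcal N$ given by \eqref{eq:form} with $\tau A$ replaced by $\tau_0g^{k+1}dx$. Then
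\[
P:=w\,(W_0h^2\mathcal H-E)=D_Y^2+(hD_x-a)^2+a'-Ew(x,hY),
\]
where
\[
a(Y)=\Big(\frac{e^{2hY}-1}{2h}\Big)^{k+1}.
\]
On $\mathcal N$, $|a|\les h^{-5}$. The energy $E$ will be bounded.

From now on, \emph{negligible} means $O(h^N)$ for all $N$. A \emph{solution} on a
region is a family $u$, polynomially bounded in $H^1$, with $Pu$ negligible.
These conditions are imposed away from the ends of the $x$-range. Norms are those
of $L^2(w\,dx\,dY)$.

Where $|Y|\ge h^{-3/k}$ we have $a'\gtrsim h^{-3}$ and $w\les h^{-2}$. The energy
inequality with nested cutoffs then shows that solutions are negligible on
$2h^{-3/k}\le|Y|\le\frac12h^{-4/k}$. We always cut them off there.

If $\zeta(x)$ increases from $0$ to $1$ inside the $x$-range of a solution $u$, its
\emph{current} is $\frac ih\int([P,\zeta]u)\bar u\,dx\,dY$. Up to a negligible error this
does not depend on $\zeta$.

\subsection{Band functions.}
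Let $\mu_0(\eta)<\mu_1(\eta)<\cdots$ be the eigenvalues of
\[
K_\eta=D_Y^2+(\eta-Y^{k+1})^2+(k+1)Y^k .
\]
They are smooth and even in $\eta$. Rescaling about $Y=\eta^{1/(k+1)}$ gives a harmonic
oscillator in the limit, so
\begin{equation}\label{eq:asym}
\mu_j(\eta)=(2j+2+o(1))(k+1)|\eta|^{k/(k+1)},\qquad|\eta|\to\infty .
\end{equation}

\begin{Lemma}\label{lem:band}
For large $k$, $\mu_0$ attains its minimum only at $0$, and $\mu_0''(0)>0$.
\end{Lemma}

\begin{proof}
As $k\to\infty$, the potential of $K_0$ tends to $0$ for $|Y|<1$ and to $\infty$ for
$|Y|>1$. So $\mu_j(0)\to\pi^2(j+1)^2/4$. Also $|Y|^{k+1}\le\frac2{k+1}K_0$ as forms.
Let $u$ be a unit vector, $u^\perp$ its part orthogonal to the even ground state
of $K_0$, and $X=\|K_0^{1/2}u^\perp\|$. Then
\[
\langle K_\eta u,u\rangle-\mu_0(0)\ge\eta^2+\tfrac12X^2-\tfrac{4|\eta|}{k+1}(4X+X^2).
\]
For $|\eta|\le k/16$ this is at least $\eta^2/2$. For $|\eta|>k/16$, the potential of
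$K_\eta$ is everywhere at least $\min(\eta^2/4,k+1)>\mu_0(0)$.
\end{proof}

\subsection{The barriers.}
The function $q_0(x,\eta)=\mu_0(\eta)-\mu_0(0)w(x,0)$ has a nondegenerate saddle at the
origin. Choose $0<\ell_1<\ell_2$ so small that two things hold for $|x|\le\ell_2$. First,
$\mu_0(0)w(x,0)<\min\mu_1$. Second, the zero set of $q_0$ consists of two arcs that
cross at the origin, with $\eta\mu_0'(\eta)>0$ on them elsewhere.

On each sheet, $|x|<\ell_2$ is the \emph{barrier}, and $\ell_1<\pm x<\ell_2$ are the right
and left \emph{leads}. The \emph{core} is what remains of $\mathcal N$ after removing
$|x|\le\ell_1$ from every sheet.

\begin{Lemma}\label{lem:barrier}
There is an interval $I_h$ of length $h$, within $O(h)$ of $\mu_0(0)$, such that
the following hold for $E\in I_h$, up to negligible errors.
\begin{enumerate}
\item On each lead there are solutions $u_\pm$ of norm $\sim1$, microlocalized on
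$\{q_0=0,\ \pm\eta>0\}$. Every solution there has the form $\alpha_+u_++\alpha_-u_-$,
and its current is $|\alpha_+|^2-|\alpha_-|^2$.
\item Let $\alpha$ be the amplitude $\alpha_+$ on the left lead and $\beta$ the
amplitude $\alpha_-$ on the right lead. Every pair $(\alpha,\beta)$ is attained by a
solution on the barrier of norm $\les h^{-1}|(\alpha,\beta)|$. For every solution on
the barrier, $\alpha_+$ on the right lead is $s_{11}\alpha+s_{12}\beta$, and $\alpha_-$ on
the left lead is $s_{21}\alpha+s_{22}\beta$. The matrix $(s_{ij})$ is unitary, and
$0.9\le|s_{22}|\le1-c$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Write $E=\mu_0(0)+he$ with $e$ bounded. Regard $P$ as a semiclassical operator in $x$
whose symbol acts in $Y$. Its principal symbol is $K_\eta-\mu_0(0)w(x,0)$. The lowest
eigenvalue of this symbol is $q_0$, which is simple, and the others are bounded below by a
positive constant. The symbol is elliptic for large $|\eta|$, so we may work
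microlocally on a bounded set.

The adiabatic reduction theorem \cite{NSo,PST} gives a pseudodifferential operator
$\mathcal U$, whose principal symbol is the ground state of $K_\eta$, and a scalar
self-adjoint operator $\mathcal Q$ with symbol $q_0+hq_1+\cdots$, such that
microlocally
\[
P\mathcal U=\mathcal U\mathcal Q,\qquad\mathcal U^*\mathcal U=1 .
\]
Here $q_1(0,0)=c_1-e$ for a constant $c_1$. The expansions of $a$ and $w$ in $h$ have
coefficients that are polynomial in $Y$. The recursion for $\mathcal U$ and
$\mathcal Q$ therefore stays in the Schwartz class in $Y$, and $\mathcal Q$ is classical.

For large $C$ the operator $P+C\mathcal U\mathcal U^*$ is elliptic. Applying this to
$u-\mathcal U\mathcal U^*u$, we see that the solutions of $P$ are exactly the
$\mathcal Uv$ with $v$ a microlocal solution of $\mathcal Q$. Currents correspond, since
$\mathcal U^*\zeta\mathcal U$ is again a step from $0$ to $1$.

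Over a lead, $\mathcal Q$ is of real principal type on each of two arcs. On each arc
its microlocal solutions are the multiples of one WKB solution. This proves (1).

At the saddle we use the theorem of Colin de Verdi\`ere and Parisse \cite{CP1,CP2}.
It states that the microlocal solutions are freely parametrized by the two incoming
amplitudes and have norm $O(|\log h|^{1/2})$. It also states that, in bases of unit
current, the connection matrix is unitary, with transmission probability
$(1+e^{c_2q_1(0,0)})^{-1}+O(h)$, where $c_2>0$. Letting $e$ range over $[e_0,e_0+1]$,
with $e_0$ large, gives (2).
\end{proof}

\subsection{Passage through the core.}
The core has $2b$ \emph{channels}. An outer channel is entered by $\alpha_+$ on a right
lead and left by $\alpha_+$ on the left lead of the next sheet. An inner channel is
entered by $\alpha_-$ on a left lead and left by $\alpha_-$ on the right lead of the same
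sheet. Near $z=0$ there are many other states with energy $E$, and we must show that
the channels do not mix with them or with each other.

\begin{Lemma}\label{lem:core}
For any solution on the core and any channel, the entering and leaving amplitudes
have the same modulus, up to a negligible error.
\end{Lemma}

\begin{proof}
We treat an outer channel. For an inner one, reverse the signs of $Y$ and $\eta$.
Continue $x$ through $Y>0$, so that $u$ is defined for $\ell_1<x<2\pi-\ell_1$ off the
slit $\{x=\pi,\ Y\le0\}$. We construct a solution on the whole strip that keeps only
the two $u_+$ components. Conservation of its current then proves the lemma.

\emph{Step 1: cutoffs.} Let $\delta=1/(10k)$, $\rho_0=h^{1-2\delta}$ and
$\rho_1=h^{1-\delta}$. By \eqref{eq:asym} there is a smooth $m(\eta)$, equal to
$3(k+1)|\eta|^{k/(k+1)}$ for large $|\eta|$, with $\mu_0\le(1-2c)m$ and
$\mu_1\ge(1+2c)m$. Put
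\[
Y_\eta=(1+\eta^2)^{1/(2k+2)},\qquad
\vartheta=\frac{Ew(x,hY_\eta)}{m(\eta)},\qquad
\mathsf c(x,\eta)=\chi_1(\vartheta)\chi_2(\eta).
\]
Here $\chi_1=1$ for $\vartheta\le1-c$ and $\chi_1=0$ for $\vartheta\ge1$. The function
$\chi_2$ is supported in $[0,2h^{-3}]$ and equals $1$ on $[\eta_1,h^{-3}]$. We take
$\eta_1>0$ less than half of every value of $|\eta|$ on $\{q_0=0\}$ over the leads.

Since $m\sim Y_\eta^k$, the inequality $\vartheta\le1$ implies
\begin{equation}\label{eq:alt}
|x-\pi|\ge10\rho_0\quad\text{or}\quad Y_\eta\ge h^{-3\delta}.
\end{equation}
Let $\kappa(x,Y)$ vanish on $\{|x-\pi|\le2\rho_0,\ Y\le2h^{-2\delta}\}$ and equal $1$
outside $\{|x-\pi|\le3\rho_0,\ Y\le3h^{-2\delta}\}$, with derivatives on these scales.

\emph{Step 2: an inequality in $Y$.} Fix $(x_0,\eta)\in\supp\mathsf c$. Let $J_0$ be
the interval $|Y|<h^{-4/k}$, restricted to $Y>h^{-2\delta}$ if $|x_0-\pi|<\rho_0$. Set
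\[
\mathcal K=D_Y^2+(\eta-a)^2+a'-Ew(x_0,hY),\qquad
\|U\|_*^2=\int|U'|^2+(m+(\eta-a)^2)|U|^2,
\]
and let $\|\cdot\|_*'$ be the dual norm. On $J_0$,
\begin{equation}\label{eq:w}
w(x_0,hY)\les m+o(1)\,(\eta-a)^2,
\end{equation}
where $o(1)\to0$ as $\eta\to\infty$. Indeed, $w\les m$ if $\eta$ is bounded or
$|Y|\ge Y_\eta/2$. Otherwise $w\les mY_\eta^2\sim Y_\eta^{k+2}$, while
$(\eta-a)^2\gtrsim Y_\eta^{2k+2}$.

We claim that
\begin{equation}\label{eq:gap}
\|U\|_*\les\|\mathcal KU\|_*',\qquad U\in H_0^1(J),
\end{equation}
in two cases:
\begin{enumerate}
\item[(A)] $(x_0,\eta)\in\supp\nabla\mathsf c$ and $J=J_0$;
\item[(B)] $|x_0-\pi|\le4\rho_0$ and $J=J_0\cap\{Y<4h^{-2\delta}\}$.
\end{enumerate}
In case (B), \eqref{eq:alt} gives $\eta-a\ge\eta/2$ on $J$, so $\mathcal K$ is
coercive by \eqref{eq:w}.

In case (A), argue by contradiction along a sequence $h\to0$. If $\eta$ converges,
the limit of $\mathcal K$ is $K_\eta-Ew(x_0,0)$. It is invertible, because on
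$\supp\nabla\mathsf c$ the number $Ew(x_0,0)$ lies strictly between $\mu_0(\eta)$ and
$\mu_1(\eta)$. If $\eta\to\infty$, center at $Y^*=a^{-1}(\eta)=Y_\eta(1+o(1))$ and
rescale by $a'(Y^*)^{-1/2}$. The interval $J$ then exhausts $\R$, by \eqref{eq:alt}
and $\eta\le2h^{-3}$. The limit of $\mathcal K/a'(Y^*)$ is $D_s^2+s^2+1-3\vartheta$.
Here either $1-c\le\vartheta\le1$, or $\eta\sim h^{-3}$ and $\vartheta\to0$, so the limit is
again invertible. In both situations \eqref{eq:w} shows that the potential is
uniformly large far from the center. Rellich's lemma gives the contradiction.

\emph{Step 3: windows.} In either case, call $\varphi(x,Y)$ a \emph{window} if it is
supported in $\{|x-x_0|\le\rho_1\}\times J$ and
$|\p_x^i\p_Y^j\varphi|\les\rho_1^{-i}h^{\delta j}$. This rectangle avoids the slit, and
$\rho\gtrsim\rho_0$ on it. Put $U_\varphi(Y)=\int\varphi\,u\,e^{-ix\eta/h}dx$. Then
\[
\mathcal KU_\varphi=\int e^{-ix\eta/h}\Big(\varphi Pu+[P,\varphi]u
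+E\big(w(x,hY)-w(x_0,hY)\big)\varphi u\Big)dx .
\]
Each of $h\p_x\varphi$, $\p_Y\varphi$ and $(w(x,hY)/w(x_0,hY)-1)\varphi$ is $h^\delta$ times
a window. So the right side is negligible apart from finitely many terms
\[
h^\delta U_{\varphi'},\qquad h^\delta\p_YU_{\varphi'},\qquad
h^\delta(\eta-a)U_{\varphi'},\qquad h^\delta w(x_0,hY)U_{\varphi'},
\]
with windows $\varphi'$. By \eqref{eq:w} and \eqref{eq:gap},
$\|U_\varphi\|_*\les h^\delta\sum\|U_{\varphi'}\|_*$ up to a negligible error. Iterating,
we find that $\|U_\varphi\|_*$ is negligible for every window.

\emph{Step 4: conclusion.} Take $\phi\in C_c^\infty(-1,1)$ equal to $1$ near $0$, and set
\[
\Xi u(x,Y)=\frac1{2\pi h}\iint e^{i(x-x')\eta/h}\,\mathsf c(x,\eta)\,
\phi\Big(\frac{x-x'}{\rho_1}\Big)u(x',Y)\,dx'd\eta .
\]
Up to a negligible error, $P\Xi(\kappa u)=\Xi[P,\kappa]u+[P,\Xi]\kappa u$. The first term
is an integral of polynomially bounded multiples of $U_\varphi$ and $\p_YU_\varphi$ from
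case (B). In the second, the commutator with $(hD_x-a)^2$ puts an $x$-derivative on
$\mathsf c$. The commutator with $w$ contains a factor $x-x'$, and integration by
parts in $\eta$ turns it into $h\p_\eta\mathsf c$. So the second term is a similar
integral from case (A).

Thus $\Xi(\kappa u)$ is a solution on the whole strip. Over the leads, $\mathsf c=1$ near
$\{q_0=0,\ \eta>0\}$ and $\mathsf c=0$ for $\eta\le0$. Hence $\Xi(\kappa u)$ equals
$\alpha_+u_+$ on both leads, as required.
\end{proof}

\begin{Lemma}\label{lem:exist}
For $E$ in a subset of $I_h$ of measure at least $3h/4$, and for each channel, there is
a solution on the core of norm $O(h^{-2})$ with these amplitudes, up to negligible
errors: $1$ entering the channel, a number of modulus $1$ leaving it, and $0$ on
all other channels.
\end{Lemma}

\begin{proof}
By the diamagnetic inequality, $\operatorname{tr}e^{-h^2\mathcal H}\les h^{-2}$. So
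$W_0h^2\mathcal H$ has $O(h^{-2})$ eigenvalues in $I_h$ or within distance $1$ of it.
Hence $\|P^{-1}\|\les h^{-3}$ on a subset of the stated measure.

Given $\mathbf a\in\C^{4b}$, let $v$ be the solution on the $2b$ leads with amplitudes
$\mathbf a$. Let $\zeta$ pass from $0$ to $1$ across each lead, in the direction of the
core, and put $u=P^{-1}[P,\zeta]v$. Then $u+(1-\zeta)v$ is a solution on the core of
norm $\les h^{-2}|\mathbf a|$, and $u-\zeta v$ is a solution on the barriers. Their
amplitudes differ by $\mathbf a$.

By Lemma \ref{lem:barrier}, the amplitudes of solutions on the barriers lie in a
subspace of dimension $2b$. Restrict $\mathbf a$ to its orthogonal complement. The
amplitude vector of the core solution then has length at least $(1-o(1))|\mathbf a|$.
By Lemma \ref{lem:core}, its entering part has length at least $|\mathbf a|/2$. So the
linear map from $\mathbf a$ to the $2b$ entering amplitudes has a bounded inverse.
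Lemma \ref{lem:core} now gives the leaving amplitudes.
\end{proof}

\subsection{The secular equation.}
Cut $\{|y|<1\}$ along a segment $x=\mathrm{const}$ in each right lead. What remains is
simply connected. A solution on the cut domain has \emph{holonomy}
$\theta\in\mathbb T^b=(\R/2\pi\mathbb Z)^b$ if, on the core side of the $j$th cut, it is
$e^{i\theta_j}$ times its continuation from the barrier side.

\begin{Proposition}\label{prop:sigma}
For $E$ as in Lemma \ref{lem:exist}, there is a piece of hypersurface
$\Sigma_E\subset\mathbb T^b$ with the following property. For every $\theta\in\Sigma_E$
there is a solution $u$ with holonomy $\theta$ and norm $O(h^{-2})$ whose norm on a
fixed compact part of the first left lead is $\gtrsim1$. The size, smoothness and
nonzero Gaussian curvature of $\Sigma_E$ are uniform in $h$ and $E$.
\end{Proposition}

\begin{proof}
Let $(\alpha_j,\beta_j)$ be the amplitudes entering the $j$th barrier. Let
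$e^{i\gamma_j}$ and $e^{i\gamma_j'}$ be the outer and inner leaving amplitudes in Lemma
\ref{lem:exist}. By Lemma \ref{lem:barrier}(1), solutions on the barriers and on the core
can be glued, with holonomy $\theta$, provided that
\[
\alpha_{j+1}=e^{i\gamma_j+i\theta_j}(s_{11}\alpha_j+s_{12}\beta_j),\qquad
e^{i\theta_j}\beta_j=e^{i\gamma'_j}(s_{21}\alpha_j+s_{22}\beta_j),
\]
with indices modulo $b$. Put $\xi_j=e^{i(\theta_j-\gamma_j')}$. The second equation gives
$\beta_j=s_{21}\alpha_j/(\xi_j-s_{22})$, which is $O(|\alpha_j|)$. Since
$s_{11}=\det(s_{ij})\,\bar s_{22}$, the first becomes
\[
\alpha_{j+1}=e^{i\gamma_j''}\,\frac{1-\bar s_{22}\xi_j}{1-s_{22}\bar\xi_j}\,\alpha_j,
\]
with $\gamma_j''$ real and independent of $\theta$. Let $\varrho=|s_{22}|$ and
$\Gamma(\theta)=2\arg(1-\varrho e^{i\theta})$. There is a solution with all $|\alpha_j|=1$
exactly when
\begin{equation}\label{eq:sec}
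\sum_{j=1}^b\Gamma(\theta_j-\theta_j^0)\equiv\gamma\pmod{2\pi},
\end{equation}
where $\theta^0$ and $\gamma$ depend only on $h$ and $E$. We have
\[
\Gamma'=\frac{2\varrho(\varrho-\cos\theta)}{|1-\varrho e^{i\theta}|^2},\qquad
\Gamma''=\frac{2\varrho(1-\varrho^2)\sin\theta}{|1-\varrho e^{i\theta}|^4}.
\]
Both are bounded below by a positive constant near $[\pi/2,3\pi/4]$. Across this
interval $\Gamma$ increases by more than $0.7$, because $\varrho\ge0.9$. Since
$0.7b>2\pi$, it contains a point $\theta^*$ with $b\Gamma(\theta^*)\equiv\gamma$. Near
$\theta^0+(\theta^*,\dots,\theta^*)$, the set \eqref{eq:sec} is a regular level set of a
uniformly convex function. Take $\Sigma_E$ to be this piece.
\end{proof}

\section{Failure of the Euclidean Threshold.}\label{sec:lower}

We prove Theorem \ref{thm:lower} for the polynomial \eqref{eq:p}. Put
\[
R=h^{-k/(4b)},\qquad N=h^{-2}R,\qquad N'=h^{24}R,\qquad \mathsf L=N^{2b+1}.
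\]
Then $\mathsf Lh^{k-4}\le1/N$. Choose $0\le\phi\le1$ in $C_c^\infty(-2,2)$, equal to $1$ on
$[-1,1]$, and let
\[
F_E(\lambda)=\phi\big(R(W_0h^2\lambda-E)\big).
\]
For $E\in I_h$ we have $\|F_E\|_{(s)}\les R^s$.

On the cut domain write $\omega=dT$. The jumps of $T$ are $\pm\Phi_j$, with a common
sign. Replacing $\Phi$ by $-\Phi$ if necessary, $e^{i\tau T}u$ is single valued when $u$
has holonomy $\tau\Phi$. Cover the compact part of the first left lead in Proposition
\ref{prop:sigma} by $O(h^{-18})$ disjoint squares of side $h^9$ in the $z$-plane. Let
$e_i$ be their $L^2(\C)$-normalized indicator functions, and define
\[
\mathcal F_E(\tau)=\sum_i\big\langle F_E(H_\tau)e^{i\tau T}e_i,\,e^{i\tau T}e_i\big\rangle\ \ge0 .
\]

\begin{Lemma}\label{lem:big}
Let $E$ be as in Lemma \ref{lem:exist}. If $|\tau-\tau_0|\le\mathsf L$ and
$\operatorname{dist}(\tau\Phi,\Sigma_E)\le1/N$, then $\mathcal F_E(\tau)\gtrsim h^4$.
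\end{Lemma}

\begin{proof}
Take $u$ from Proposition \ref{prop:sigma} with $|\theta-\tau\Phi|\le1/N$, and normalize it in
$L^2(\C)$. Correct its holonomy to $\tau\Phi$ by a factor $e^{i\varphi}$, with $\varphi$
supported in the right leads and $|\nabla\varphi|\les1/N$. Let
$\tilde u=e^{i\tau T+i\varphi}u$. By \eqref{eq:A}, on $\mathcal N$,
\[
|\tau A-\tau\,dT-d\varphi-\tau_0g^{k+1}dx|\les\mathsf Lh^{k-4}+h^{3k-18}+1/N\les1/N .
\]
With $\lambda=E/(W_0h^2)$, comparison of the forms \eqref{eq:form} therefore gives
\[
\|(H_\tau+\lambda)^{-1/2}(H_\tau-\lambda)\tilde u\|_2\les1/N .
\]
Now $F_E(\lambda')=1$ when $|\sqrt{\lambda'}-\sqrt\lambda|\le c/(hR)$. Hence
\[
\|\tilde u-F_E(H_\tau)^{1/2}\tilde u\|_2\les hR/N=h^3.
\]
The norm of $u$ on the squares is $\gtrsim h^2$, and $\|\nabla u\|_2\les h^{-6}$ on the cut domain
because $|a|\les h^{-5}$. Poincar\'e's inequality gives
$\sum|\langle u,e_i\rangle|^2\gtrsim h^4$. By Bessel's inequality,
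\[
\mathcal F_E(\tau)\ge\sum_i\big|\langle F_E(H_\tau)^{1/2}\tilde u,e^{i\tau T}e_i\rangle\big|^2\gtrsim h^4 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lower}]
Let $\chi_{\mathsf L}(\tau)=\chi((\tau-\tau_0)/\mathsf L)$, where $0\le\chi\in C_c^\infty(-1,1)$
has integral $1$. By the spectral theorem, $\int\mathcal F_E(\tau)\,dE\les h^{-18}/R$. So we can
fix $E$ as in Lemma \ref{lem:exist} with
\begin{equation}\label{eq:avg}
\int\mathcal F_E\,\chi_{\mathsf L}\,d\tau\les\mathsf Lh^{-19}/R .
\end{equation}

Let $\nu$ be a smooth probability measure on $\Sigma_E$. By stationary phase,
$|\hat\nu(n)|\les|n|^{-(b-1)/2}$. Let $\nu_1$ be the convolution of $\nu$ with a
nonnegative mollifier of radius $1/N$. Let $\nu_2$ be obtained from $\nu_1$ by a smooth,
even Fourier cutoff that equals $1$ for $|n|\le N'$ and $0$ for $|n|\ge2N'$. Then
$|\nu_1|\les N$ and $|\nu_2|\les N'$. The Fourier coefficients of $\nu_1-\nu_2$ are
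$O(N'^{-(b-1)/2})$, and they decay rapidly for $|n|\gg N$. Put
\[
\mathsf m(\tau)=\chi_{\mathsf L}(\tau)\,(\nu_1-\nu_2)(\tau\Phi).
\]
By \eqref{eq:dioph}, the frequencies $n\cdot\Phi$ with $|n|\le N^2$ are separated by
$cN^{-2b}=cN/\mathsf L$. Expanding in Fourier series, we get
\[
\int\chi_{\mathsf L}(\tau)\nu_1(\tau\Phi)\,d\tau\sim\mathsf L,\qquad
\|\hat{\mathsf m}\|_\infty\les\mathsf LN'^{-(b-1)/2},\qquad
\|\hat{\mathsf m}\|_2\les\mathsf L^{1/2}N .
\]
Lemma \ref{lem:big} and \eqref{eq:avg} now give, for small $h$,
\begin{equation}\label{eq:low}
\int\mathcal F_E\,\mathsf m\,d\tau\ge c\,\mathsf Lh^4-CN'\mathsf Lh^{-19}/R\gtrsim\mathsf Lh^4 .
\end{equation}

Let $\tilde\chi_{\mathsf L}$ be a cutoff on the same scale that equals $1$ on
$\supp\chi_{\mathsf L}$. Define $u_i$ and $v_i$ on $M^p$ by requiring their Fourier
transforms at frequency $-\tau$ to be $\tilde\chi_{\mathsf L}(\tau)e^{i\tau T}e_i$ and
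$\mathsf m(\tau)e^{i\tau T}e_i$. By Plancherel's theorem, the left side of \eqref{eq:low} is
$2\pi\sum_i\langle F_E(4\Box)u_i,v_i\rangle$.

Let $q$ have conjugate exponent $q'=10(b+1)$. The factor $e^{i\tau T}$ only shears
the variable $t$, and $\|e_i\|_q\|e_i\|_{q'}=1$. Interpolating the two bounds on
$\hat{\mathsf m}$, we obtain
\[
\|u_i\|_q\|v_i\|_{q'}\les\mathsf L^{1/q'}\|\hat{\mathsf m}\|_{q'}
\les\mathsf L\,N'^{-(b-1)/2}N^{1/10}.
\]
There are $O(h^{-18})$ indices $i$, so \eqref{eq:low} yields
\[
\|F_E(4\Box)\|_{L^q\to L^q}\gtrsim h^{12b+11}R^{(b-1)/2-1/10}\ge R^{b/2-1},
\]
where the last step uses $k\ge200b^2$.

If $\|F\|_{(s)}<\infty$ implied $L^q$ boundedness, the closed graph theorem would bound
the left side by $CR^s$. Letting $h\to0$ shows that $s\ge b/2-1$.
\end{proof}

\renewcommand{\refname}{References.}
\begin{thebibliography}{99}\footnotesize
\bibitem{CCMS} V. Casarino, M. Cowling, A. Martini and A. Sikora, Spectral multipliers for the Kohn Laplacian on forms on the sphere in $\C^n$, J. Geom. Anal. 27 (2017).
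\bibitem{CC} J. Chalker and P. Coddington, Percolation, quantum tunnelling and the integer Hall effect, J. Phys. C 21 (1988).
\bibitem{Ch91} M. Christ, On the $\bar\partial$ equation in weighted $L^2$ norms in $\C^1$, J. Geom. Anal. 1 (1991).
\bibitem{ChM} M. Christ, $L^p$ bounds for spectral multipliers on nilpotent groups, Trans. Amer. Math. Soc. 328 (1991).
\bibitem{CP1} Y. Colin de Verdi\`ere and B. Parisse, \'Equilibre instable en r\'egime semi-classique I, Comm. Partial Differential Equations 19 (1994).
\bibitem{CP2} Y. Colin de Verdi\`ere and B. Parisse, Singular Bohr--Sommerfeld rules, Comm. Math. Phys. 205 (1999).
\bibitem{DM} G. M. Dall'Ara and A. Martini, A robust approach to sharp multiplier theorems for Grushin operators, Trans. Amer. Math. Soc. 373 (2020).
\bibitem{HY} Z. Han and Z. Yang, A sharp spectral multiplier theorem on the Engel group, arXiv:2610.08976.
\bibitem{He} W. Hebisch, Multiplier theorem on generalized Heisenberg groups, Colloq. Math. 65 (1993).
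\bibitem{HS} B. Helffer and J. Sj\"ostrand, Semi-classical analysis for Harper's equation III, M\'em. Soc. Math. France 39 (1989).
\bibitem{Ma} A. Martini, Joint functional calculi and a sharp multiplier theorem for the Kohn Laplacian on spheres, Math. Z. 286 (2017).
\bibitem{MM} A. Martini and D. M\"uller, Spectral multipliers on 2-step groups: topological versus homogeneous dimension, Geom. Funct. Anal. 26 (2016).
\bibitem{MMN} A. Martini, D. M\"uller and S. Nicolussi Golo, Spectral multipliers and wave equation for sub-Laplacians: lower regularity bounds of Euclidean type, J. Eur. Math. Soc. 25 (2023).
\bibitem{MaMe} G. Mauceri and S. Meda, Vector-valued multipliers on stratified groups, Rev. Mat. Iberoamericana 6 (1990).
\bibitem{MS} D. M\"uller and E. M. Stein, On spectral multipliers for Heisenberg and related groups, J. Math. Pures Appl. 73 (1994).
\bibitem{NRSW} A. Nagel, J.-P. Rosay, E. M. Stein and S. Wainger, Estimates for the Bergman and Szeg\"o kernels in $\C^2$, Ann. of Math. 129 (1989).
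\bibitem{NS} A. Nagel and E. M. Stein, The $\Box_b$-heat equation on pseudoconvex manifolds of finite type in $\C^2$, Math. Z. 238 (2001).
\bibitem{NSW} A. Nagel, E. M. Stein and S. Wainger, Balls and metrics defined by vector fields I, Acta Math. 155 (1985).
\bibitem{NSo} G. Nenciu and V. Sordoni, Semiclassical limit for multistate Klein--Gordon systems: almost invariant subspaces, and scattering theory, J. Math. Phys. 45 (2004).
\bibitem{PST} G. Panati, H. Spohn and S. Teufel, Space-adiabatic perturbation theory, Adv. Theor. Math. Phys. 7 (2003).
\bibitem{Pe} V. Peller, Hankel operators in the perturbation theory of unbounded self-adjoint operators, in Analysis and Partial Differential Equations, Dekker, 1990.
\bibitem{Rai} A. Raich, One-parameter families of operators in $\C$, J. Geom. Anal. 16 (2006), 353--374.
\bibitem{St} B. Street, The $\Box_b$ heat equation and multipliers via the wave equation, Math. Z. 263 (2009).
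\end{thebibliography}
\end{document}
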